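# Large deviations and the gradient structure of the Lennard-Jones fluid, with and without inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** The large deviations of independent particles single out a gradient structure for their limit equation. We prove the corresponding statement for a dense fluid in three dimensions. The particles interact at microscopic range through an untruncated potential of Lennard-Jones type, and follow Langevin dynamics with an arbitrary mass $m\ge0$. At every temperature and density, and with no assumption on the phase diagram, the diffusively rescaled density satisfies a full large-deviation principle. The rate function does not depend on $m$. It is the energy–dissipation functional of the Wasserstein gradient flow of the thermodynamic free energy, although detailed balance fails for $m>0$. The main step shows that the microscopic stress cannot concentrate, because thin load-bearing structures buckle.

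## 1 Introduction

A dissipative equation can usually be written as a gradient flow in many ways. Mielke, Peletier and Renger [MPR14] showed how an underlying particle system selects one of them. If the system satisfies a dynamical large-deviation principle with a suitable time symmetry, then the rate function is the energy–dissipation functional of a gradient system. For independent Brownian particles this gives the Wasserstein gradient flow of the entropy [JKO98].

Models of dense fluids commonly keep the Wasserstein dissipation and replace the entropy by the thermodynamic free energy. Justifying this along the lines of [MPR14] requires a large-deviation principle, and there are three obstacles. The forces are singular and are not small. Phase transitions may make the limit equation degenerate. Finally, molecules have inertia, which destroys detailed balance; [MPR14, Section 5] asks what to expect in that case. This leads to the question:

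> *Do the large deviations of a dense molecular fluid generate a gradient structure, and does that structure survive inertia and phase transitions?*

We answer both parts affirmatively for the standard model of molecular simulation.

### 1.1 The particle system

Fix exponents $3<p<s$ with $s>6$, and put $w(r)=r^{-s}+r^{-p}$. We assume that $V\in C^3(0,\infty)$ satisfies, for some $r_0\in(0,1]$,
$$
r^k|V^{(k)}(r)|\le Cw(r)\quad(k=0,\dots,3),\qquad -rV'(r)\ge cr^{-s}\quad(r\le r_0).\tag{1.1}
$$
The main example is the Lennard-Jones potential $c_1r^{-12}-c_2r^{-6}$.

Place $N=L^3$ particles on the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^3$ and extend the configuration periodically. The energy is $H=\frac12\sum_{i\ne j}V(r_{ij})$, where $r_{ij}=|x_i-x_j|$, $i$ runs over one period, and $j$ runs over the whole extension. For a fixed mass $m>0$ the dynamics is
$$
dx_i=v_i\,dt,\qquad m\,dv_i=-\nabla_iH\,dt-v_i\,dt+\sqrt2\,dW_i.\tag{1.2}
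$$
For $m=0$ we read (1.2) as $dx_i=-\nabla_iH\,dt+\sqrt2\,dW_i$. Temperature, density and friction have been set to one by a choice of units. Since (1.1) is invariant under rescaling, all their values are covered.

Let $\mathcal H=H+\frac m2|v|^2$, and let $\mathbb P_N$ be the law of the process started from its invariant measure $\pi_N\propto e^{-\mathcal H}$. Almost surely there are no collisions. We study the empirical process
$$
\rho^{(N)}_t=\frac1N\sum_i\delta_{x_i(L^2t)/L},\qquad t\in[0,T],
$$
in $C([0,T];\mathcal P(\mathbb T))$, where $\mathbb T=\mathbb T_1$ and $\mathcal P(\mathbb T)$ carries the narrow topology.

### 1.2 From the particle system to a gradient system

Let $f(\varrho)$ be the free energy per unit volume at density $\varrho$ (Section 2.2), and let $P=\varrho f'-f$ be the pressure. The pressure is constant on every interval of phase coexistence. Put
$$
\mathcal F(\rho)=\int_{\mathbb T}f(\rho)\,dx-f(1),
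$$
with $\mathcal F=\infty$ for measures without a density, and
$$
\|\sigma\|^2_{H^{-1}(\rho)}=\inf\Big\{\int\rho|b|^2:\ \sigma+\operatorname{div}(\rho b)=0\Big\}.
$$

Our first main result, Theorem 4.2, is the large-deviation principle
$$
\operatorname{Prob}\big(\rho^{(N)}\approx\rho\big)\sim e^{-N\left(\mathcal F(\rho_0)+\int_0^T\mathscr L(\rho_t,\dot\rho_t)\,dt\right)},\qquad
\mathscr L(\rho,\dot\rho)=\tfrac14\|\dot\rho-\Delta P(\rho)\|_{H^{-1}(\rho)}^2 .
$$
Our second main result, Theorem 4.4, shows that along every curve of finite cost
$$
\mathscr L(\rho,\dot\rho)=\Psi(\rho,\dot\rho)+\Psi^*\big(\rho,-D\mathcal S(\rho)\big)+\tfrac d{dt}\mathcal S(\rho),\tag{1.3}
$$
where $\mathcal S=\frac12\mathcal F$, $\Psi(\rho,\sigma)=\frac14\|\sigma\|^2_{H^{-1}(\rho)}$ and $\Psi^*(\rho,\xi)=\int\rho|\nabla\xi|^2$. This is the relation between an L-function and a gradient system introduced in [MPR14].

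### 1.3 The main difficulty

One has to replace the microscopic stress by the pressure, up to events of superexponentially small probability. Energy bounds control the stress only in $L^1$. A vanishing fraction of the particles, arranged in chains or shells, could therefore carry a macroscopic load.

We exclude this as follows. A strongly compressed particle is either braced in all directions or linearly unstable, and unstable particles are expensive to maintain. Up to a controlled error, the stress therefore lies in a cone of uniformly positive definite matrices. Force balance bounds its divergence, and an elliptic estimate then gives an $L^q$ bound with $q>1$.

For the lower bound we must also approximate arbitrary curves of finite cost, knowing little about $P$ beyond its monotonicity. This is done in the appendix.

### 1.4 Relation with earlier work

For independent or mean-field particles, the link between large deviations and Wasserstein gradient flows goes back to [DG87, ADPZ11]. Inertial mean-field particles are treated in [DPZ13]. For interactions of microscopic range, the closest work is that of Gavish, Nyquist and Peletier [GNP19], who treat hard rods in one dimension by an exact map to point particles. The rate function above is the one predicted by fluctuating hydrodynamics; see for instance [S+26]. We know of no earlier proof of it for Lennard-Jones interactions, with or without inertia.

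The limit equation $\dot\rho=\Delta P(\rho)$ was derived for repulsive potentials in one dimension by Varadhan [Var91] and, with inertia, by Olla and Varadhan [OV91]. Results in higher dimensions were obtained under a moment hypothesis [Uch00], or for smooth solutions away from phase transitions [BL99, Tre02]. See [FLR20] for a review, and [GH26] for the role of integrability in large deviations of lattice systems.

We follow the general scheme of [GPV88, KOV89]. Testing force balance against a configuration-dependent field is an idea from [Var91]. Lemma 3.5 is a variant of estimates in [FS84, Ser18, GRS24], and uses their duality with fully nonlinear equations. The use of $L^1$ theory for the controlled equation in a lower bound is due to Fehrman and Gess [FG23].

## 2 Stress, pressure and free energy

In Sections 2 and 3 we use the microscopic units of (1.2). Constants $c,C>0$ do not depend on $N$, which is taken large.

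### 2.1 Local energy and stress

Let $r_i$ be the minimum of $1$ and the distance from $x_i$ to the nearest other particle. Put
$$
A=\sum_ir_i^{-s},\qquad\gamma=1+s/3>3 .
$$
The balls of radius $r_i/2$ about the $x_i$ are disjoint, and each particle is the nearest neighbour of at most twelve others. The particles with $r_j\ge r_i$ are $r_i$-separated, so for $b>3$
$$
\sum_{j:\,r_j\ge r_i}r_{ij}^{-b}\le Cr_i^{-b},\qquad\text{and hence}\qquad\sum_{i\ne j}r_{ij}^{-b}\le C\sum_ir_i^{-b}.\tag{2.1}
$$
By (1.1), $V(r)\ge cr^{-s}\mathbb 1_{r\le1}-C(1+r)^{-p}$. With $\alpha=\min\{1,(p-3)/2\}$ we obtain
$$
cA-CN\le H\le CA,\qquad\sum_{i\ne j}w(r_{ij})\le CA,\qquad\sum_{i\ne j}w(r_{ij})\min\{1,r_{ij}/\ell\}\le C\ell^{-\alpha}A.\tag{2.2}
$$
The same definitions and bounds apply to finite configurations in $\mathbb R^3$.

Let $\mu=\sum_i\delta_{x_i}$ and $\hat r_{ij}=(x_i-x_j)/r_{ij}$. The Irving–Kirkwood stress is the matrix-valued measure
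$$
\Sigma=\mu\,\mathrm{Id}-\frac12\sum_{i\ne j}r_{ij}V'(r_{ij})\,\hat r_{ij}\otimes\hat r_{ij}\int_0^1\delta_{(1-\tau)x_i+\tau x_j}\,d\tau .
$$
We write $\Sigma=\mu\,\mathrm{Id}+\Sigma^{\rm near}+\Sigma^{\rm far}$, according to whether $r_{ij}<r_0$ or not. By $|\Sigma^{\rm far}|$ we mean the sum of the absolute values of the far terms.

For a vector field $\xi=(\xi_i)$ on configuration space define
$$
\mathcal D\xi=\sum_i\big(\operatorname{div}_i\xi_i-\xi_i\cdot\nabla_iH\big).
$$
If $\zeta$ is a vector field on $\mathbb T_L$, then
$$
\xi_i=\zeta(x_i)\quad\Longrightarrow\quad\mathcal D\xi=\langle\Sigma,\nabla\zeta\rangle.\tag{2.3}
$$

Pairings are integrals over one period. Norms are normalized:
$$
\|\phi\|_q^q=\frac1N\int_{\mathbb T_L}|\phi|^q,\qquad\|F\|_{-1,q}=\sup\Big\{\frac1N\langle F,\zeta\rangle:\ \int\zeta=0,\ \|\nabla\zeta\|_{q'}\le1\Big\}.
$$
Let $\chi$ be the probability density on $\mathbb R^3$ proportional to $e^{-\sqrt{1+|x|^2}}$, so that $|\nabla\chi|\le\chi$, and let $\chi_\eta=\eta^{-3}\chi(\cdot/\eta)$. For $\ell>1$ let $\kappa_\ell$ be the uniform density on the centred cube of side $\ell$, and put $\kappa_1=\chi$. Then $\kappa_\ell\le C\kappa_\ell*\chi$, and every measure $\nu$ satisfies
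$$
\|\nu*\kappa_\ell\|_q\le CL^{3/q'}N^{-1}|\nu|(\mathbb T_L).\tag{2.4}
$$
Finally, define the periodic fields $\mathsf n,\mathsf e$ and the matrices $M_i$ by
$$
\mathsf n=\sum_i\chi(\cdot-x_i),\qquad\mathsf e=\sum_ir_i^{-s}\chi(\cdot-x_i),\qquad M_i=\sum_{j:\,r_{ij}<r_0}r_{ij}^{-s}\,\hat r_{ij}\otimes\hat r_{ij}.
$$
Note that $\|\mathsf e\|_1=A/N$.

**Lemma 2.1.** *For every configuration,*

1. $\mathsf n+\mathsf n^\gamma\le C\mathsf e$;
2. $c\sum_iM_i\,\chi(\cdot-x_i)\le\Sigma^{\rm near}*\chi\le C\mathsf e\,\mathrm{Id}$;
3. $\||\Sigma^{\rm far}|*\chi\|_{\gamma/2}\le C\|\mathsf n\|_\gamma^2$.

*Proof.* Disjointness of the balls gives $\sum_ir_i^3\chi(\cdot-x_i)\le C$, and Hölder's inequality gives (1). Along a near segment $\chi$ varies by a bounded factor, so (2) follows from (1.1) and (2.1). For (3), smear both end points of each far pair over a unit ball:
$$
|\Sigma^{\rm far}|*\chi\le C\int_0^1\!\int_{\mathbb R^3}(1+|h|)^{-p}\,\big[(\mathsf n\,\mathsf n(\cdot+h))*\chi\big](\cdot-\tau h)\,dh\,d\tau .
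$$
Now use Minkowski's inequality and $p>3$. ∎

### 2.2 The equation of state

For $B\subset\mathbb R^3$ let $Z(B,n)=\frac1{n!}\int_{B^n}e^{-H}$, with free boundary conditions, and let $\pi_{B,n}$ be the corresponding probability measure. The potential is stable and tempered, so the thermodynamic limit exists [Rue69, Section 3.4]. That is, there is a continuous convex $f:[0,\infty)\to\mathbb R$ with $f(0)=0$ such that, along the dilates $B$ of any fixed parallelepiped,
$$
\log Z(B,n)=-|B|\big(f(n/|B|)+o(1)\big),\tag{2.5}
$$
uniformly for bounded $n/|B|$.

**Lemma 2.2.** *The function $f$ is $C^1$ on $(0,\infty)$, and $f(\varrho)\ge c\varrho^\gamma-C$. The pressure is locally Lipschitz, with*
$$
c(\varrho+\varrho^\gamma)\le P(\varrho)\le C(\varrho+\varrho^\gamma),\qquad0\le P'(\varrho)\le CP(\varrho)/\varrho .
$$

*Proof.* The function $\phi(\lambda)=\lambda f(1/\lambda)$ is convex, and $P(1/\lambda)=-\phi'(\lambda)$. We have
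$$
-C+c\lambda^{-s/3}\le\phi(\lambda)+\log\lambda\le C+C\lambda^{-s/3}.
$$
The lower bound follows from (2.2) and $\sum r_i^3\le C|B|$. The upper bound follows by confining each particle to the middle of its own cubic cell. Difference quotients of $\phi$ over $[\lambda/2,\lambda]$ and over $[\lambda,K\lambda]$, with $K$ large and fixed, give the bounds on $P$ for both one-sided derivatives.

Let $|B|=\lambda n$. Non-negativity of the entropy of $\pi_{B,n}$ relative to the uniform measure gives $\int H\,d\pi_{B,n}\le\log(|B|^n/n!)-\log Z(B,n)$. Hence $\int A\,d\pi_{B,n}\le Cn(1+\lambda^{-s/3})$. For $|t|\le1$, (2.2) gives $H(e^ty)+H(e^{-t}y)-2H(y)\le Ct^2A(y)$. Rescaling the integrals $Z(e^{\pm t}B,n)$ and using Jensen's inequality, we find
$$
\phi(e^{3t}\lambda)+\phi(e^{-3t}\lambda)-2\phi(\lambda)\le Ct^2(1+\lambda^{-s/3}).
$$
So $\phi$ is locally $C^{1,1}$, and $0\le P'(1/\lambda)=\lambda^2\phi''(\lambda)\le C(1+\lambda^{-s/3})$. ∎

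For a finite configuration $y$, let $\Sigma[y]$ be the integral of its stress over $\mathbb R^3$.

**Lemma 2.3.** *For all $\Lambda,\varepsilon>0$ there is $c>0$ such that, for large cubes $B$ and all $n$,*
$$
\pi_{B,n}\Big(A\le\Lambda|B|,\ \ \big|\Sigma[y]/|B|-P(n/|B|)\,\mathrm{Id}\big|\ge\varepsilon\Big)\le e^{-c|B|}.
$$

*Proof.* We may assume $\varrho=n/|B|\le\Lambda$. It suffices to treat, for one fixed symmetric matrix $M$, the event $G$ on which $A\le\Lambda|B|$ and $M:\Sigma[y]\ge|B|(P(\varrho)\operatorname{tr}M+\varepsilon)$.

Let $R=\mathrm{Id}+tM$ with $t>0$ small. A change of variables and Taylor's formula give
$$
Z(RB,n)\ge Z(B,n)\int_Ge^{tM:\Sigma[y]-Ct^2|B|}\,d\pi_{B,n}.
$$
On the other hand, $\lambda f(\varrho/\lambda)\ge f(\varrho)-(\lambda-1)P(\varrho)$ by convexity. Taking $\lambda=\det R$ in (2.5) gives
$$
\log\frac{Z(RB,n)}{Z(B,n)}\le|B|\big(tP(\varrho)\operatorname{tr}M+Ct^2+o(1)\big).
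$$
Thus $\log\pi_{B,n}(G)\le-|B|(t\varepsilon-Ct^2-o(1))$. Choose $t$ small. ∎

**Lemma 2.4.** *Under $\pi_N$, the measures $\rho^{(N)}_0$ satisfy a large-deviation principle with speed $N$ and rate function $\mathcal F$.*

*Proof.* Divide $\mathbb T_L$ into $k^3$ equal cubes $B_a$. We claim that the integral of $e^{-H}/N!$ over the configurations with occupation numbers $(n_a)$ is $e^{o(N)}\prod_aZ(B_a,n_a)$.

For the lower bound, confine the particles to slightly smaller concentric cubes. The interaction between different cubes, periodic copies included, is then $O(N^2L^{-p})=o(N)$. Now use (2.5) and the continuity of $f$.

For the upper bound, the set $\{A>\Lambda N\}$ contributes at most $e^{(C-c\Lambda)N}$. On its complement $\|\mathsf n\|_3$ is bounded, and the interaction between different cubes is at least
$$
-C\int_{\mathbb T_L}\mathsf n^2\,\big(1+\operatorname{dist}(\cdot,\textstyle\bigcup_a\partial B_a)\big)^{3-p}=-o(N).
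$$

Write $\rho^k$ for the piecewise constant average of $\rho$ on the corresponding partition of $\mathbb T$. The claim gives a large-deviation principle for $(\rho_0^{(N)})^k$ with rate $\mathcal F$. Let $k\to\infty$, using that $\rho^k\to\rho$ uniformly in $\rho$, that $\mathcal F(\rho^k)\le\mathcal F(\rho)$, and that $\mathcal F$ is lower semicontinuous. ∎

## 3 From stress to pressure

Let $Q_N$ be a law on paths over $[0,TL^2]$ with finite relative entropy. By Girsanov's theorem [Léo12], the particles solve (1.2) under $Q_N$ with an additional adapted force $u=(u_i)$, and
$$
\operatorname{Ent}(Q_N|\mathbb P_N)=\operatorname{Ent}(Q_{N,0}|\pi_N)+\tfrac14E_{Q_N}\int_0^{TL^2}|u|^2\,dt.\tag{3.1}
$$
We call $(Q_N)$ *tame* if, for some $\Lambda$, we have $\operatorname{Ent}(Q_N|\mathbb P_N)\le\Lambda N$ and $\sup_t\mathcal H\le\Lambda N$ almost surely.

Throughout this section $(Q_N)$ is tame, and $\mathbb E$ denotes expectation under $Q_N$ at a uniformly distributed time $t\in[0,TL^2]$. Thus $\mathbb E|u|^2\le CL$ and $m|v|^2\le CN$. The configuration stays in a compact subset of $\Omega=\{A<CN\}$, where $\|\mathsf e\|_1+\|\mathsf n\|_\gamma\le C$.

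### 3.1 Integration by parts

We use the Feynman–Kac bound [KL99, Appendix 1, Section 7]. If $G$ is continuous, and $\int G_t\,g^2\,d\pi_N$ is at most the Dirichlet form of $g$ for all $t$ and $g$, then $E_{\mathbb P_N}\exp\int G\,dt\le1$. For $m>0$ the Dirichlet form is $m^{-2}\int|\nabla_vg|^2d\pi_N$. In that case the bound follows by Trotter splitting and Fatou's lemma, because the Hamiltonian flow preserves $\pi_N$.

For $m=0$, an integration by parts therefore gives
$$
E_{\mathbb P_N}\exp\int\big(\mathcal D\xi-|\xi|^2\big)\,dt\le1.\tag{3.2}
$$
For $m>0$, let $\mathcal M$ be the Maxwellian law of $v$. The Gaussian logarithmic Sobolev inequality gives
$$
E_{\mathbb P_N}\exp\Big(\frac1{2m}\int G\,dt\Big)\le1\qquad\text{if }\int e^{G(t,x,v)}\mathcal M(dv)\le1\text{ for all }t,x.\tag{3.3}
$$

**Lemma 3.1.** *There is a random vector $v'$ with $\mathbb E|v'|^2\le CL$ such that:*

- *if $m=0$, then $\mathbb E\,\mathcal D\xi=\mathbb E\,\xi\cdot v'$ for all locally Lipschitz $\xi(t,x)$;*
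- *if $m>0$, then $g=v-v'$ has law $\mathcal M$ and is independent of $(t,x)$.*

*In both cases, with essential suprema over $[0,TL^2]\times\Omega$,*
$$
|\mathbb E\,\mathcal D\xi|\le C\Big(L\,\mathbb E\big[|\xi|^2+|\partial_t\xi|^2+\|\nabla\xi\|_{\rm HS}^2\big]\Big)^{1/2}+CL\sup\|\nabla\xi\|_{\rm op}+CL^{-1/2}\sup|\xi|.\tag{3.4}
$$

*Proof.* The law of $(t,x)$ is absolutely continuous, so by mollification we may take $\xi$ smooth.

If $m=0$, the entropy inequality and (3.2) give $\mathbb E\,\mathcal D\xi\le\mathbb E|\xi|^2+CL$. Rescale $\xi$ and apply the Riesz representation theorem.

If $m>0$, the entropy inequality gives $\mathbb EG\le CL$ for all bounded continuous $G$ as in (3.3). So the conditional law of $v$ given $(t,x)$ has mean entropy at most $CL$ relative to $\mathcal M$. Talagrand's inequality $W_2^2(\cdot,\mathcal M)\le\frac2m\operatorname{Ent}(\cdot|\mathcal M)$ [Tal96] provides the coupling $v=g+v'$. Itô's formula for $m\,\xi\cdot v$ gives
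$$
\Big|\mathbb E\big[m\,v\cdot(\nabla\xi)v-\xi\cdot\nabla H+(m\,\partial_t\xi-\xi)\cdot v+\xi\cdot u\big]\Big|\le CL^{-2}\sqrt N\sup|\xi| .
$$
Insert $v=g+v'$. The term $m\,g\cdot(\nabla\xi)g$ has mean $\mathbb E\operatorname{div}\xi$, and $(m\,\partial_t\xi-\xi)\cdot g$ has mean zero. The remaining terms are bounded by the right-hand side of (3.4), by the Cauchy–Schwarz inequality. ∎

### 3.2 Force balance

For $m>0$, a bar denotes convolution in time with a fixed smooth probability density, supported in $(-1,1)$ and positive on $[-\frac12,\frac12]$. For $m=0$ the bar has no effect.

From now on $q\le6/5$. We ignore times within distance $2$ of the end points. They have probability $O(L^{-2})$, while by (2.4) the $L^q$ norms concerned are $O(L^{1/2})$.

**Lemma 3.2.** *For $1<q\le6/5$, $1\le\ell\le L$ and $0<\tau\le1$,*
$$
\mathbb E\big\|(1-e^{\tau L^2\Delta})\operatorname{div}\bar\Sigma*\kappa_\ell\big\|_{-1,q}\le C\big(\ell^{-1/2}+\tau^{1/4}\big).
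$$
*In particular, $\mathbb E\|\operatorname{div}\bar\Sigma*\chi\|_{-1,q}\le C$.*

*Proof.* For $b\in\mathbb R^{3N}$ write $F[b]=\sum_ib_i\delta_{x_i}$. By Cauchy–Schwarz, $\|F[b]*\kappa_\ell\|_{3/2}^2\le C\|\mathsf n\|_3|b|^2/N$. The embedding $L^{3/2}(\mathbb T)\subset H^{-1/2}(\mathbb T)$ and scaling then give
$$
\big\|(1-e^{\tau L^2\Delta})F[b]*\kappa_\ell\big\|_{-1,2}^2\le C\tau^{1/2}|b|^2/L.\tag{3.5}
$$

*The case $m=0$.* Let $\zeta_k$ run through a real Fourier basis of vector fields, with wave vectors $k\ne0$ and $\|\zeta_k\|_2=1$. Put $Y_k=\langle\Sigma,\nabla\zeta_k\rangle$. By (1.1) and (2.2), $|\sum_i\zeta_k(x_i)\cdot\nabla_iY_k|\le C|k|^2A$. Lemma 3.1, applied to $\xi_i=Y_k\zeta_k(x_i)$, gives
$$
\mathbb EY_k^2\le C|k|^2N+\mathbb E\langle F[v'],\zeta_k\rangle^2 .
$$
Multiply by $N^{-2}|k|^{-2}|\hat\kappa_\ell(k)|^2(1-e^{-\tau L^2|k|^2})^2$ and sum. The first term contributes at most $C\int\kappa_\ell^2\le C\ell^{-3}$, and the second is bounded by (3.5).

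*The case $m>0$.* Let $K=\sum_i(m\,v_i\otimes v_i-\mathrm{Id})\delta_{x_i}$. The momentum balance reads
$$
\operatorname{div}(\Sigma+K)\,dt=-m\,d\big(F[v]\big)-F[v]\,dt+F[u]\,dt+\sqrt2\,F[dW].
$$
Average in time, moving the time derivative onto the kernel, and estimate each term separately.

The terms $F[u]$ and $F[v']$ are covered by (3.5). Independence and the Sobolev inequality give
$$
\mathbb E\|F[g]*\kappa_\ell\|_{-1,2}^2\le C\|\kappa_\ell\|^2_{L^{6/5}(\mathbb R^3)}\le C/\ell .
$$
Itô's isometry gives the same bound for the stochastic integral. If $v$ is replaced by $g$ in $K$, independence gives $\mathbb E\|K*\kappa_\ell\|_2^2\le C\ell^{-3}$. The error of this replacement has mean total mass at most $C\sqrt{NL}=CN/L$. By (2.4),
$$
\mathbb E\|K*\kappa_\ell\|_q\le C\ell^{-3/2}+CL^{-1/2}.\tag{3.6}
$$

The last assertion is the case $\tau=\ell=1$, since $1-e^{L^2\Delta}$ has a uniformly bounded inverse on distributions of mean zero. ∎

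### 3.3 Buckling and higher integrability

Because of the operator norm in (3.4), we can exploit the instability of a particle only when its energy is below $L^2$. We first dispose of larger energies with a multiplier of Morawetz type. Fix
$$
\delta=\frac1{4s},\qquad a=L^{-(2-\delta)/s},\qquad\text{so that}\qquad L^{-1/3}\le a\le L^{-4\delta}.
$$

**Lemma 3.3.** $\ \mathbb E\sum_{i:\,r_i\le a}r_i^{-s}\le CL^{3-\delta}$.

*Proof.* Let $\vartheta$ be a smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $R=L^{1-2\delta}$ and, with $|z|$ the distance to $0$ on $\mathbb T_L$,
$$
\psi(z)=\frac{\vartheta(|z|/R)\,z}{\sqrt{a^2+|z|^2}},\qquad\xi_j=\sum_i\vartheta(r_i/a)\,\psi(x_j-x_i).
$$
On $\Omega$, at most $h=CNa^s=CL^{1+\delta}$ of the weights $\vartheta(r_i/a)$ are non-zero. Since $\|\mathsf n\|_3\le C$, a ball of radius $2R$ contains at most $n_R=CLR^2=CL^{3-4\delta}$ particles. By (2.3),
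$$
\mathcal D\xi=\sum_i\vartheta(r_i/a)\langle\Sigma,\nabla\psi(\cdot-x_i)\rangle+O(h/a).
$$
The error comes from differentiating the weights and the centres.

We have $\nabla\psi\ge(ca^{-1}\mathbb 1_{|z|\le a}-C/R)\,\mathrm{Id}$. The measure $\mu\,\mathrm{Id}+\Sigma^{\rm near}$ is positive semidefinite and has mass at most $CN$. If $r_i\le a$, it has mass at least $cr_i^{-s}$ within distance $a$ of $x_i$.

For the far pairs, the bounds $|\psi|\le1$ and $|\nabla\psi|\le C/|z|$ give
$$
|\psi(y)-\psi(z)|\le C|y-z|\int_0^1\big(1+|(1-\tau)y+\tau z|\big)^{-1}d\tau\qquad\text{if }|y-z|\ge r_0 .
$$
By Lemma 2.1(3) and $(\gamma/2)'<3$, they contribute at most $CL^2$ for each $i$. Therefore
$$
\mathcal D\xi\ge\frac ca\sum_{r_i\le a}r_i^{-s}-Ch\Big(\frac NR+L^2+\frac1a\Big)\ge\frac1a\Big(c\sum_{r_i\le a}r_i^{-s}-CL^{3-\delta}\Big).
$$

The Jacobian of $\xi$ has three parts.

- Differentiating $\psi$ in $x_j$ gives a block-diagonal matrix, with operator norm at most $Ch/a$ and Hilbert–Schmidt norm at most $Ch\sqrt{n_R}/a$.
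- Differentiating $\psi$ in $x_i$ gives a matrix with Hilbert–Schmidt norm at most $C\sqrt{hn_R}/a$.
- The Jacobian of the weights has boundedly many entries in each row and column, each $O(1/a)$. It is multiplied by the matrix $(\psi(x_j-x_i))$, with $i$ restricted to $r_i\le 2a$. The product has Hilbert–Schmidt norm at most $C\sqrt{hn_R}/a$.

Also $|\xi|\le h\sqrt{n_R}$. So (3.4) gives
$$
a\,\mathbb E\,\mathcal D\xi\le C\big(h\sqrt{Ln_R}+L\sqrt{hn_R}+Lh\big)\le CL^{3-\delta}.\qquad∎
$$

Call particle $i$ *braced* if $M_i\ge\theta r_i^{-s}\,\mathrm{Id}$, and *loose* otherwise. Let $\mathsf e_{\rm loose}$ be the part of $\mathsf e$ that comes from loose particles.

**Lemma 3.4.** *If $\theta>0$ and $q-1>0$ are small enough, then $\mathbb E\|\mathsf e_{\rm loose}\|_q\le C$.*

*Proof.* Put
$$
\sigma_i=1+\sum_jr_{ij}^{-2}w(r_{ij}),\qquad t_i=1+\sum_j(1+r_{ij})^{-p}.
$$
Then $\sigma_i\ge r_i^{-s-2}$, $|\nabla_i^2H|\le C\sigma_i$ and $\sum_it_i\le CA$. The Hessian of one pair term is $(V'/r)\,\mathrm{Id}+(V''-V'/r)\,\hat r\otimes\hat r$. By (1.1) there is thus $c_0>0$ such that
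$$
\nabla_i^2H\le(-4c_0\sigma_i+Ct_i)\,\mathrm{Id}+Cr_i^{-2}M_i .
$$
Call $i$ *unstable* if $\nabla_i^2H$ has an eigenvalue at most $-3c_0\sigma_i$. For small $\theta$, the last inequality shows that
$$
i\text{ loose}\quad\Longrightarrow\quad i\text{ unstable}\quad\text{or}\quad r_i^{-s-2}\le Ct_i.\tag{3.7}
$$

We now push each unstable particle away from its saddle. Let $\varphi:\mathbb R\to[0,1]$ be Lipschitz, zero below $c_0$ and one above $2c_0$. Put $\lambda_i=\max\{r_i,a\}^{-s-\delta}$ and
$$
\xi_i=-\frac{\lambda_i}{\sqrt{\sigma_i}}\int_{S^2}\varphi\Big(-\frac{\nu\cdot\nabla_i^2H\,\nu}{\sigma_i}\Big)\arctan(z_{i,\nu})\,\nu\,d\nu,\qquad z_{i,\nu}=\frac{\nu\cdot\nabla_iH}{\sqrt{\sigma_i}} .
$$

To bound derivatives, let $\beta_{ii}=1$. For $j\ne i$ let $\beta_{ij}=\sigma_i^{-1}r_{ij}^{-2}w(r_{ij})$, summed over the periodic images of $j$, and add $1$ if $j$ is the nearest neighbour of $i$. Then
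$$
|\nabla_j\nabla_iH|\le C\sigma_i\beta_{ij},\qquad\frac{|\nabla_j\sigma_i|+|\nabla_j\nabla_i^2H|}{\sigma_i}+\frac{|\nabla_j\lambda_i|}{\lambda_i}\le\frac{C\beta_{ij}}{r_i}.
$$
In $\nabla_j\xi_i$, the term in which $\nabla_iH$ is differentiated is $O(\lambda_i\beta_{ij})$. All other terms are $O(\lambda_ir_i^{s/2}\beta_{ij})$, because $\arctan z$ and $z/(1+z^2)$ are bounded. Keeping the first term explicitly for $j=i$, we get
$$
\operatorname{div}_i\xi_i-\xi_i\cdot\nabla_iH\ge\lambda_i\int_{S^2}\varphi(\cdots)\Big[\frac{c_0}{1+z_{i,\nu}^2}+z_{i,\nu}\arctan z_{i,\nu}\Big]d\nu-Cr_i^{-s}.
$$
The bracket is bounded below by a positive constant. If $i$ is unstable, then $\varphi=1$ on a spherical cap of fixed size. Hence
$$
\mathcal D\xi\ge c\sum_{i\text{ unstable}}\lambda_i-CA .
$$

The row sums of $(\beta_{ij})$ are at most $3$. For the column sums, use
$$
\sigma_i^{-1}r_{ij}^{-2}w(r_{ij})\le2r_i^3\min\{r_{ij}^{-3},r_{ij}^{-5}\}
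$$
and compare with an integral over the disjoint balls. On $\Omega$ this gives $\sum_i\beta_{ij}\le C(1+|\log r_j|)\le C\log L$. Schur's test yields $\|\nabla\xi\|_{\rm op}\le Ca^{-s-\delta}\sqrt{\log L}\le CL^2$. Moreover
$$
|\xi|^2+\|\nabla\xi\|_{\rm HS}^2\le C\sum_i\lambda_i^2\le Ca^{-s-2\delta}A\le CL^5 .
$$
So (3.4) gives $\mathbb E\,\mathcal D\xi\le CN$. Together with (3.7), this shows that
$$
\mathsf e':=\sum_{i\text{ loose},\ r_i>a}r_i^{-s-\delta}\chi(\cdot-x_i)\qquad\text{satisfies}\qquad\mathbb E\|\mathsf e'\|_1\le C .
$$

Finally, Hölder's inequality gives
$$
\mathsf e_{\rm loose}\le(\mathsf e')^{s/(s+\delta)}\,\mathsf n^{\delta/(s+\delta)}+\sum_{r_i\le a}r_i^{-s}\chi(\cdot-x_i).
$$
Since $\|\mathsf n\|_3\le C$, the first term has bounded mean $L^q$ norm for $q$ close to $1$. So does the second if $q'\ge3/\delta$, by Lemma 3.3 and (2.4). ∎

**Lemma 3.5.** *Let $\mathsf B$ be a continuous symmetric matrix field on $\mathbb T_L$ with $c\,e\,\mathrm{Id}\le\mathsf B\le C\,e\,\mathrm{Id}$ for some function $e>0$. For $1<q<3/2$,*
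$$
\|e\|_q\le C'\big(\|e\|_1+\|\operatorname{div}\mathsf B\|_{-1,q}\big),
$$
*where $C'$ depends only on $c$, $C$ and $q$.*

*Proof.* By scaling we may take $L=1$. Let $D_R\subset\mathbb R^3$ be the ball of radius $R$, and let $0\le h\in C_c^\infty(D_1)$. Solve Pucci's equation
$$
\inf_{c\,\mathrm{Id}\le M\le C\,\mathrm{Id}}M:\nabla^2\phi=h\quad\text{in }D_4,\qquad\phi=0\quad\text{on }\partial D_4 .
$$
The operator is concave and uniformly elliptic, so there is a solution that is $C^2$ in the interior. Since $q'>3$, the Alexandrov–Bakelman–Pucci estimate and Caffarelli's estimate give
$$
\|\phi\|_{C^1(D_2)}+\|\phi\|_{W^{2,q'}(D_2)}\le C\|h\|_{L^{q'}} ;
$$
see [CC95, Chapters 3 and 6–9]. Let $0\le\zeta\in C_c^\infty(D_2)$ equal $1$ on $D_1$. Then
$$
\int eh\le\int\zeta\,\mathsf B:\nabla^2\phi\le\int\mathsf B:\nabla^2(\zeta\phi)+C\|e\|_1\|h\|_{L^{q'}} .
$$
After periodizing $\zeta\phi$, the first term on the right is at most $C\|\operatorname{div}\mathsf B\|_{-1,q}\|h\|_{L^{q'}}$. As $D_1$ contains a period cell, duality proves the claim. ∎

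**Proposition 3.6.** *There is $q>1$ such that $\mathbb E\|\mathsf e\|_q\le C$.*

*Proof.* Put $\mathsf B=(\mathsf n+\mathsf e_{\rm loose})\,\mathrm{Id}+\Sigma^{\rm near}*\chi$. By Lemma 2.1, $c\,\mathsf e\,\mathrm{Id}\le\mathsf B\le C\mathsf e\,\mathrm{Id}$, and the same holds with bars. Moreover
$$
\mathsf B=\Sigma*\chi-\Sigma^{\rm far}*\chi+\mathsf e_{\rm loose}\,\mathrm{Id}.
$$
Lemmas 2.1(3), 3.2, 3.4 and 3.5 therefore give $\mathbb E\|\bar{\mathsf e}\|_q\le C$ for some $q>1$. This finishes the case $m=0$.

For $m>0$ we must remove the bar. Let $\mathsf k=\sum_i|v_i|^2\chi(\cdot-x_i)$. The decomposition $v=g+v'$ and (2.4) give $\mathbb E\|\mathsf k\|_q\le C$. The field $\mathsf e_1=\sum_ir_i^{-1}\chi^{1/s}(\cdot-x_i)$ satisfies
$$
\mathsf e\le\mathsf e_1^s,\qquad\mathsf e+\mathsf e_1+|\partial_t\mathsf e_1|\le C(\mathsf e+\mathsf k)*\chi^{1/s}.
$$
Here we used $r^{-2}|v|\le r^{-4}+|v|^2$ and the bound on the number of nearest-neighbour relations.

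Put $Z=(\bar{\mathsf e}+\bar{\mathsf k})*\chi^{1/s}$, so that $\mathbb E\|Z\|_q\le C$. On the unit time interval centred at $t$ we have $\sup\mathsf e\le CZ_t^s$ and $\int\mathsf e\,dt'\le CZ_t$, pointwise in space. With $q_1=1+(q-1)/s$ this gives
$$
\int\|\mathsf e\|_{q_1}^{q_1}\,dt'\le C\|Z_t\|_q^q .
$$
Interpolation with $\|\mathsf e\|_1\le C$ yields $q_2>1$ such that $\|\mathsf e\|_{q_2}\le C\|\mathsf e\|_{q_1}^{q_1/q}$. By Jensen's inequality, $\int\|\mathsf e\|_{q_2}\,dt'\le C\|Z_t\|_q$. Take expectations. ∎

### 3.4 Local equilibrium

Put $\mathsf p=P(\mu*\kappa_\ell)$. Convergence in measure refers to the product of the law behind $\mathbb E$ with the normalized Lebesgue measure on $\mathbb T_L$.

**Lemma 3.7.** *As first $N\to\infty$ and then $\ell\to\infty$, we have $\Sigma*\kappa_\ell-\mathsf p\,\mathrm{Id}\to0$ in measure.*

*Proof.* Let $B$ be a cube of side $\ell$ with a uniformly distributed centre, which we take as origin. Seen from there, the configuration has intensity one. Let $y\in B^n$ list the particles in $B$ in random order. With $z$ running over the periodic extension of the other particles, put
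$$
U=\sum_zV(|\cdot-z|)\in C^1(\bar B),\qquad\omega=\sum_zw(\operatorname{dist}(z,B)).
$$
We have $\mathbb EA(y)\le C\ell^3$. For fixed $\ell$, the probability of finding a particle within distance $\varepsilon$ of $\partial B$ is $O(\varepsilon)$. So $\omega$ is tight, and $\omega$ controls $\|U\|_{C^2(\bar B)}$. Hence $(n,y,\omega,U)$ is tight as $N\to\infty$. In every limit, $y$ lies almost surely in the connected open set $O_n$ of distinct interior points.

*Step 1: limits are Gibbsian.* Fix $n$, a permutation-equivariant $\zeta\in C_c^\infty(O_n;\mathbb R^{3n})$, and a smooth compactly supported function $\Theta$ of $\omega$ and finitely many values of $U$. Let $\xi^B$ move the particles in $B$ by $\Theta\zeta(y)$ if there are exactly $n$ of them, and let it vanish otherwise.

This field is locally Lipschitz, because it vanishes when a particle is close to $\partial B$. On its support, where $\omega$ is bounded,
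$$
|\nabla_j\xi^B_i|\le C\,\mathbb 1_{x_i\in B}\,(1+\operatorname{dist}(x_j,B))^{-p}.
$$
Let $\xi$ be the integral of $\xi^B$ over all centres in $\mathbb T_L$. Its entries are bounded, and so are the row and column sums of $\nabla\xi$. Thus (3.4) gives $|\mathbb E\,\mathcal D\xi|\le C\sqrt{LN}=o(N)$.

The periodic images of $y$ exert forces $O(L^{-p})$. So every limit law satisfies
$$
E\Big[\mathbb 1_{\{n\text{ particles}\}}\,\Theta\,\Big(\operatorname{div}\zeta-\zeta\cdot\nabla\big(H(y)+\textstyle\sum_iU(y_i)\big)\Big)\Big]=0 .
$$
Since $O_n$ is connected, the conditional law of $y$ given $(n,\omega,U)$ has density proportional to $e^{-H(y)-\sum U(y_i)}$.

*Step 2: the boundary is negligible.* Let $B'=(1-\tau)B$, and consider the conditions
$$
A(y)\le\Lambda\ell^3,\qquad\sup_{B'}|U|\le\tau,\qquad\sum_iU(y_i)\ge-\tau\ell^3.\tag{3.8}
$$
We have $\mathbb E\sup_{B'}|U|\le C_\tau\ell^{3-p}$. Averaging over the centre and using the last bound in (2.2), we also have
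$$
\mathbb E\Big|\sum_iU(y_i)\Big|+\mathbb E\big|\Sigma(B)-\Sigma[y]\big|\le C\ell^{3-\alpha}.
$$
So (3.8) fails with probability at most $C/\Lambda+o(1)$ as $\ell\to\infty$, and we may replace $\Sigma(B)$ by $\Sigma[y]$.

Consider the closed event on which (3.8) holds and $|\ell^{-3}\Sigma[y]-P(n/\ell^3)\,\mathrm{Id}|\ge\varepsilon$. When $\sup_{B'}|U|\le\tau$, the conditional partition function is at least $e^{-\tau n}Z(B',n)$. By Step 1 and Lemma 2.3, the limit probability of the event is therefore at most
$$
e^{\tau(1+\Lambda)\ell^3}\,e^{-c\ell^3}\max_{n\le\Lambda\ell^3}\frac{Z(B,n)}{Z(B',n)},
$$
with $c$ independent of $\tau$. By (2.5) this tends to zero if $\tau$ is small. Finally let $\Lambda\to\infty$. ∎

**Proposition 3.8.** *For every smooth matrix field $M$ on $[0,T]\times\mathbb T$,*
$$
\lim_{\eta\to0}\limsup_{N\to\infty}\mathbb E\Big|\frac1N\big\langle\Sigma,M(t/L^2,\cdot/L)\big\rangle-\int_{\mathbb T}P\big(\rho^{(N)}_{t/L^2}*\chi_\eta\big)\operatorname{tr}M(t/L^2,\cdot)\Big|=0 .
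$$

*Proof.* Write $o(1)$ for terms that vanish as first $N\to\infty$ and then $\ell\to\infty$. By Lemmas 2.1 and 2.2,
$$
|\Sigma*\kappa_\ell|+\mathsf p\le C\big(\mathsf e+|\Sigma^{\rm far}|*\chi\big)*\kappa_\ell,\qquad P(\mu*\kappa_\ell*\chi_{\eta L})\le C\,\mathsf e*\kappa_\ell*\chi_{\eta L}.
$$
These fields have deterministically bounded $L^1$ norms and, by Proposition 3.6, bounded mean $L^q$ norms. They are therefore uniformly integrable. Lemma 3.7 and interpolation give
$$
\mathbb E\|\Sigma*\kappa_\ell-\mathsf p\,\mathrm{Id}\|_{q_1}=o(1)\qquad(1\le q_1<q).
$$

For $q_1>1$ and $\phi$ of mean zero, the Calderón–Zygmund inequality gives $\|\phi\|_{q_1}\le C\|\nabla\phi\|_{-1,q_1}$. Together with Lemma 3.2 this yields
$$
\mathbb E\|(1-e^{\tau L^2\Delta})\bar{\mathsf p}\|_1\le C\tau^{1/4}+o(1).
$$
The bar may be dropped. Indeed, for $m>0$ the kinetic energy bound shows that $\mu*\kappa_\ell$ changes by $O(1/\ell)$ in $L^1$ during a unit of time, so $\mathbb E\|\bar{\mathsf p}-\mathsf p\|_1=o(1)$. Taking $\tau=\eta$, we obtain, uniformly in $z$,
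$$
\mathbb E\|\mathsf p(\cdot+Lz)-\mathsf p\|_1\le C\eta^{1/4}+C|z|\eta^{-1/2}+o(1).\tag{3.9}
$$

It remains to move an average inside $P$. For $\varepsilon,\Lambda>0$ there is $C$ such that, for every probability average $\langle\cdot\rangle$ and every $b\in[0,\Lambda]$,
$$
\min\{1,|P(\langle\varrho\rangle)-b|\}\le\varepsilon+C\langle|P(\varrho)-b|\rangle .
$$
To see this, note that $I=P^{-1}[b-\varepsilon,b+\varepsilon]$ is a bounded interval, that $\operatorname{dist}(\varrho,I)\le C|P(\varrho)-b|$, and that $\operatorname{dist}(\cdot,I)$ is convex.

Apply this with $\varrho=\mu*\kappa_\ell$, the weight $\chi_{\eta L}(x-\cdot)$, and $b=\mathsf p(x)$. By (3.9), $P(\mu*\kappa_\ell*\chi_{\eta L})-\mathsf p\to0$ in measure, and hence in $L^1$, as $N\to\infty$, $\ell\to\infty$ and $\eta\to0$ in this order. For fixed $\eta$, removing $\kappa_\ell$ from this expression and from $\langle\Sigma*\kappa_\ell,M\rangle/N$ costs $O(\ell/L)$. ∎

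## 4 Large deviations and the gradient structure

We return to macroscopic units for curves on $\mathbb T$. Let $\mathcal A$ be the set of $\rho\in C([0,T];\mathcal P(\mathbb T))$ such that
$$
\sup_t\mathcal F(\rho_t)<\infty,\qquad\nabla P(\rho)\in L^1,\qquad\int_0^T\!\!\int\frac{|\nabla P(\rho)|^2}\rho<\infty .
$$
We consider the controlled equation
$$
\dot\rho=\Delta P(\rho)-\operatorname{div}(\rho b),\tag{4.1}
$$
in the sense of distributions. Put $I_T=\infty$ outside $\mathcal A$. On $\mathcal A$ define
$$
I_T(\rho)=\int_0^T\mathscr L(\rho_t,\dot\rho_t)\,dt=\inf\Big\{\frac14\iint\rho|b|^2:\ \text{(4.1) holds}\Big\}.
$$
By the Riesz representation theorem, $I_T(\rho)=\sup_\phi\{\Gamma_\phi(\rho)-\iint\rho|\nabla\phi|^2\}$ on $\mathcal A$, where $\phi$ is smooth and
$$
\Gamma_\phi(\rho)=\langle\rho_T,\phi_T\rangle-\langle\rho_0,\phi_0\rangle-\iint\big(\rho\,\partial_t\phi+P(\rho)\Delta\phi\big).
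$$
Let $\Gamma_\phi^\eta$ be the same functional with $P(\rho*\chi_\eta)$ in place of $P(\rho)$. It is continuous, and it converges to $\Gamma_\phi$ on $\mathcal A$ as $\eta\to0$.

### 4.1 Controlled particle systems

**Lemma 4.1.**

1. *$\mathbb P_N(\sup_t\mathcal H>\Lambda N)\le e^{(C-\Lambda/2)N}$.*
2. *The processes $\rho^{(N)}$ are exponentially tight under $\mathbb P_N$.*
3. *Let $\operatorname{Ent}(Q_N|\mathbb P_N)=O(N)$, with force $u$ as in (3.1). As first $N\to\infty$ and then $\eta\to0$,*
$$
\Gamma^\eta_\phi(\rho^{(N)})-\frac1{NL}\int_0^{TL^2}\sum_i\nabla\phi(t/L^2,x_i/L)\cdot u_i\,dt\to0\quad\text{in }Q_N\text{-probability}.
$$

*Proof.* (1) For every $m\ge0$, the generator applied to $e^{\mathcal H/2}$ is at most $CA^2e^{\mathcal H/2}$. By (2.2) this has $\pi_N$-mean at most $e^{CN}$. Apply Dynkin's formula at the first time that $\mathcal H$ exceeds $\Lambda N$, and use stationarity.

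(2) For smooth time-independent $\phi$ and real $\lambda$,
$$
\log E_{\mathbb P_N}\exp\big(\lambda N\langle\rho^{(N)}_t-\rho^{(N)}_{t'},\phi\rangle\big)\le C\lambda^2N|t-t'|\,\|\nabla\phi\|_\infty^2 .
$$
For $m>0$ this is (3.3) with $G$ affine in $v$. For $m=0$ it follows from Itô's formula, (3.2) and the Cauchy–Schwarz inequality. Chaining, applied to a countable dense family of $\phi$, gives exponential tightness.

(3) Apply Itô's formula to $N^{-1}\sum_i(\phi+mL^{-1}v_i\cdot\nabla\phi)(t/L^2,x_i/L)$. For $m>0$ the transport and friction terms cancel. With $K=0$ if $m=0$, we obtain
$$
\begin{aligned}
\langle\rho^{(N)},\phi\rangle\Big|_0^T-\int_0^T\langle\rho^{(N)},\partial_t\phi\rangle
={}&\frac1{NL^2}\int_0^{TL^2}\langle\Sigma+K,\nabla^2\phi\rangle\,dt\\
&+\frac1{NL}\int_0^{TL^2}\sum_i\nabla\phi\cdot(u_i\,dt+\sqrt2\,dW_i)+O\Big(\frac{m\sup_t|v|}{L\sqrt N}\Big).
\end{aligned}
$$
The martingale has variance $O(1/N)$. By (1) and the entropy inequality, the event $\{\sup_t\mathcal H\le\Lambda N\}$ has $Q_N$-probability $1-O(1/\Lambda)$. Conditioning on it gives a tame sequence. For that sequence the last term vanishes, the term with $K$ vanishes by (3.6), and Proposition 3.8 applies to $\Sigma$. Let $\Lambda\to\infty$. ∎

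### 4.2 The first main result

**Theorem 4.2.** *Assume (1.1), and let $m\ge0$ and $T>0$. Under $\mathbb P_N$, the processes $\rho^{(N)}$ satisfy a large-deviation principle in $C([0,T];\mathcal P(\mathbb T))$ with speed $N$ and good rate function*
$$
I(\rho)=\mathcal F(\rho_0)+I_T(\rho).
$$

*Proof.* Let $\mathcal U_r(\rho)$ be the ball of radius $r$ about $\rho$, and put
$$
\underline I(\rho)=-\lim_{r\to0}\limsup_{N\to\infty}\frac1N\log\mathbb P_N\big(\rho^{(N)}\in\mathcal U_r(\rho)\big).
$$
Define $\overline I$ in the same way with $\liminf$. Both functions are lower semicontinuous. By exponential tightness, it suffices to show that $\overline I\le I\le\underline I$.

*Upper bound.* Suppose $\underline I(\rho)<\infty$. Stationarity and Lemma 2.4 give $\mathcal F(\rho_t)\le\underline I(\rho)$ for all $t$.

Along a subsequence we can choose $r_N\to0$ such that $\mathcal U_{r_N}(\rho)$ has probability $e^{-N(\underline I(\rho)+o(1))}$. Condition $\mathbb P_N$ on this event and on $\sup_t\mathcal H\le\Lambda N$, with $\Lambda$ large. By Lemma 4.1(1), this gives a tame sequence $Q_N$ with $\operatorname{Ent}(Q_N|\mathbb P_N)/N\to\underline I(\rho)$, under which $\rho^{(N)}\to\rho$.

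Apply (3.4) to $\xi_i=L\zeta(t/L^2,x_i/L)$, with $\zeta$ smooth, and divide by $N$. On the right only the term $\mathbb E|\xi|^2$ survives. By (2.3) and Proposition 3.8,
$$
\Big|\iint P(\rho)\operatorname{div}\zeta\Big|\le C\Big(\iint\rho|\zeta|^2\Big)^{1/2}.
$$
Hence $\rho\in\mathcal A$. Next, $\frac14|u_i|^2\ge L^{-1}\nabla\phi\cdot u_i-L^{-2}|\nabla\phi|^2$. So Lemma 4.1(3) and Fatou's lemma give
$$
\liminf_N\frac1{4N}E_{Q_N}\int|u|^2\,dt\ge\Gamma_\phi(\rho)-\iint\rho|\nabla\phi|^2
$$
for every $\phi$. Lemma 2.4 gives $\liminf_N\operatorname{Ent}(Q_{N,0}|\pi_N)/N\ge\mathcal F(\rho_0)$. By (3.1), $\underline I(\rho)\ge I(\rho)$.

*Lower bound.* Call a drift $b$ *regular* if it is continuous and $\sup_t\|\nabla b_t\|_{L^r}\le Cr$ for all $r\ge2$. Suppose that $\rho\in\mathcal A$ solves (4.1) with a regular $b$.

Let $Q_N$ have the force $u_i=L^{-1}b(t/L^2,x_i/L)$. Let its initial law be $\pi_N$ conditioned on a neighbourhood of $\rho_0$ that shrinks slowly with $N$. By Lemma 2.4, the initial entropy is at most $N(\mathcal F(\rho_0)+o(1))$.

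The total entropy is $O(N)$. By the entropy inequality, Lemma 4.1(2) and the upper bound, the laws of $\rho^{(N)}$ under $Q_N$ are tight, and their limits are concentrated on $\{\underline I<\infty\}\subset\mathcal A$. By Lemma 4.1(3), the limits are concentrated on solutions of (4.1) that start at $\rho_0$. By Lemma A.1 the only such solution is $\rho$. Thus $\rho^{(N)}\to\rho$ under $Q_N$, and the usual change-of-measure inequality gives
$$
\overline I(\rho)\le\limsup_N\frac1N\operatorname{Ent}(Q_N|\mathbb P_N)\le\mathcal F(\rho_0)+\frac14\iint\rho|b|^2 .
$$
Proposition A.2 and the lower semicontinuity of $\overline I$ now give $\overline I\le I$ everywhere. ∎

**Remark 4.3.** By Varadhan's lemma, the theorem extends to local Gibbs initial laws proportional to $e^{\sum_i\phi(x_i/L)}\pi_N$, with $\phi$ continuous. Only the initial cost changes. The case $b=0$ of the lower-bound argument contains the corresponding law of large numbers.

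### 4.3 The second main result

We interpret $\nabla D\mathcal S(\rho)=\frac12\nabla f'(\rho)$ as $\nabla P(\rho)/(2\rho)$. The following is then the integrated form of (1.3).

**Theorem 4.4.** *If $I_T(\rho)<\infty$, then for all $t\in[0,T]$,*
$$
\int_0^t\mathscr L(\rho,\dot\rho)=\frac12\mathcal F(\rho_t)-\frac12\mathcal F(\rho_0)+\frac14\int_0^t\|\dot\rho\|^2_{H^{-1}(\rho)}+\frac14\int_0^t\!\!\int\frac{|\nabla P(\rho)|^2}\rho .
$$

*Proof.* The law $\mathbb P_N$ is invariant under reversing time and, if $m>0$, the velocities. So the rate function of Theorem 4.2 on $[0,t]$ is invariant under time reversal. As in [MPR14], this gives
$$
\mathcal F(\rho_0)+\frac14\int_0^t\|\dot\rho-\Delta P(\rho)\|^2_{H^{-1}(\rho)}=\mathcal F(\rho_t)+\frac14\int_0^t\|\dot\rho+\Delta P(\rho)\|^2_{H^{-1}(\rho)} .
$$
Average the two sides and use the parallelogram law. We obtain the claim with $\|\Delta P(\rho)\|^2_{H^{-1}(\rho)}$ in place of $\int|\nabla P(\rho)|^2/\rho$. It remains to show, at almost every time, that $\nabla P(\rho)/\rho$ is an $L^2(\rho)$-limit of gradients of $C^1$ functions.

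Define
$$
S(z)=\min\{z^{1/2},z^{1/(2\gamma)}\},\qquad\text{so that}\qquad c\varrho\le S(P(\varrho))^2\le C\varrho.\tag{4.2}
$$
Then $h=S(P(\rho))$ lies in $H^1$, because $|\nabla h|\le C|\nabla P(\rho)|/\sqrt\rho$. The gradient of $h$ vanishes almost everywhere on the countably many level sets that correspond to flat pieces of $P$. Hence $\nabla P(\rho)/\rho=\beta(h)\nabla h$ for a Borel function $\beta$. By density it suffices to treat $\beta\in C_c(0,\infty)$.

Let $h_\eta=h*\chi_\eta$. The fields $\beta(h_\eta)\nabla h_\eta$ are gradients, and they converge in measure to $\beta(h)\nabla h$. Since $|\nabla h_\eta|\le h_\eta/\eta$,
$$
\sqrt\rho\,|\beta(h_\eta)\nabla h_\eta|\le C|\nabla h_\eta|+C|h-h_\eta|/\eta .
$$
The right-hand side converges in $L^2$, because $\chi$ is even. Vitali's theorem concludes the proof. ∎

## 5 Conclusion and discussion

For the Lennard-Jones fluid in three dimensions, the large-deviation rate function is the energy–dissipation functional of a gradient system. The driving functional is one half of the thermodynamic free energy. The dissipation potential is that of independent particles, so the interaction enters only through the equation of state.

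*Deviations from detailed balance.* For $m>0$ the generator is neither symmetric nor elliptic. In the mean-field setting of [DPZ13], the velocities are part of the macroscopic state, and a Hamiltonian term remains in the rate function. Here the velocities relax on the microscopic time scale. Symmetry under their reversal then suffices for (1.3).

*Phase transitions.* The proof neither needs nor decides whether $P$ has flat pieces. If it has, the density may oscillate between coexisting phases. Only the pressure is shown to be compact.

*Scope.* The singular core enters through (2.1) and (3.7), and hard spheres are not covered. For $m>0$, the bound on the thermal momentum in Lemma 3.2 requires at least three dimensions, while the exponents in Lemma 3.3 require at most three. We make no claim about other dimensions, or about a mass that grows with $N$.

## Appendix A. The controlled equation

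We prove the two results used in the lower bound. All norms are on $\mathbb T$.

**Lemma A.1.** *For a regular drift $b$, equation (4.1) has at most one solution in $\mathcal A$ with a given initial value.*

**Proposition A.2.** *If $I(\rho)<\infty$, there are solutions $\rho^n\in\mathcal A$ of (4.1), with regular drifts $b^n$, such that $\rho^n\to\rho$ and*
$$
\limsup_n\Big(\mathcal F(\rho_0^n)+\frac14\iint\rho^n|b^n|^2\Big)\le I(\rho).
$$

*Proof of Lemma A.1.* For $\rho\in\mathcal A$ we have $\nabla P(\rho)\in L^2_tL^{3/2}_x$. So $\rho$ and $P(\rho)$ lie in $L^2_{t,x}$, which justifies the following computation by mollification.

Let $\rho,\tilde\rho$ be two solutions, and let $-\Delta\psi=\rho-\tilde\rho$. Since $\gamma>3$, the field $\nabla\psi$ is bounded. Monotonicity of $P$ and an integration by parts give
$$
\frac d{dt}\frac12\|\nabla\psi\|_2^2\le\int(\rho-\tilde\rho)\,b\cdot\nabla\psi=\int\nabla b:\big(\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2\,\mathrm{Id}\big).\tag{A.1}
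$$
Thus $y=\|\nabla\psi\|_2^2$ satisfies $\dot y\le Cry^{1-1/r}$, and so $y\le(Ct)^r$ for all $r\ge2$. As in Yudovich's argument, letting $r\to\infty$ gives $y=0$ on a fixed time interval. Iterate. ∎

The proposition follows from three lemmas. The first truncates the density at the price of a small source, the second removes the source, and the third makes the drift regular. Fix $\rho$ with $I(\rho)<\infty$, let $b$ be its optimal drift, and put $J=\rho b-\nabla P(\rho)$.

**Lemma A.3.** *For every $\varepsilon>0$ there are $0<k_1<\varepsilon$ and $k_2>1/\varepsilon$ with the following property. Put $\rho^*=\min\{\max\{\rho,k_1\},k_2\}$ and $J^*=\mathbb 1_{k_1<\rho<k_2}J$. For all $0\le t_0<t_1<\dots\le T$, the distributions*
$$
\nu_j=\rho^*_{t_j}-\rho^*_{t_{j-1}}+\operatorname{div}\int_{t_{j-1}}^{t_j}J^*\,dt
$$
*are measures, and $\sum_j|\nu_j|(\mathbb T)\le\varepsilon$.*

*Proof.* We truncate at levels where $P$ is non-degenerate. For small $c_0>0$ let
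$$
E=\{k>0:\ |P(r)-P(k)|\ge c_0|r-k|\ \text{ for all }r\ge0\}.
$$

*Step 1: the set $E$ is large.* By Lemma 2.2 there is $\lambda$ with $P(\lambda r)\ge2P(r)$ for all $r$. Let $k\in[R,\lambda R]\setminus E$. For small $c_0$ the defining inequality can fail only at some $r<\lambda k$. So $k$ lies in an open interval $I\subset(0,2\lambda^2R)$ with $dP(I)<c_0|I|$. Choosing subcovers of overlap at most two, we get
$$
dP([R,\lambda R]\setminus E)\le4c_0\lambda^2R\le P(R)/2
$$
if $c_0$ is small. On the other hand $dP([R,\lambda R])\ge P(R)$, and $P'\le CP(R)/R$ on this interval. Hence $|E\cap[R,\lambda R]|\ge cR$ for all $R$. So $\int_Edk/k$ diverges both at $0$ and at $\infty$.

*Step 2: a gradient bound.* Let $\rho_\eta=\rho*\chi_\eta$ and $J_\eta=J*\chi_\eta$. Write $\langle\cdot\rangle$ for the average with weight $\chi_\eta(x-\cdot)$, and suppose that $k=\rho_\eta(t,x)\in E$. Since $\langle\rho-k\rangle=0$, we have for either sign
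$$
\eta|\nabla\rho_\eta|\le2\langle(\rho-k)_\pm\rangle\le2c_0^{-1}\langle(P(\rho)-P(k))_\pm\rangle .
$$
For one of the two signs, the last average is at most $\langle|P(\rho)-\langle P(\rho)\rangle|\rangle$. This is at most $C\eta\langle|\nabla P(\rho)|\rangle$, by the $L^1$ Poincaré inequality for log-concave measures [Bob99]. Two applications of Cauchy–Schwarz give
$$
\iint\mathbb 1_{\rho_\eta\in E}\frac{|\nabla\rho_\eta||J_\eta|}{\rho_\eta}\le C\Big(\iint\frac{|\nabla P(\rho)|^2}\rho\Big)^{1/2}\Big(\iint\frac{|J|^2}\rho\Big)^{1/2}<\infty .
$$

*Step 3: choice of the levels.* Let $F_\eta(k)=\int_0^T\int_{\{\rho_\eta=k\}}|J_\eta|\,d\mathscr H^2\,dt$. By the coarea formula and Fatou's lemma, along a sequence $\eta\to0$,
$$
\int_E\liminf_\eta F_\eta(k)\,\frac{dk}k<\infty .
$$
By Step 1, we have $\liminf_\eta F_\eta(k)<\varepsilon/2$ on sets of positive measure in $(0,\varepsilon)$ and in $(1/\varepsilon,\infty)$.

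For almost every $k$, the set $\{\rho=k\}$ is null, and
$$
\partial_t\min\{\rho_\eta,k\}+\operatorname{div}(\mathbb 1_{\rho_\eta<k}J_\eta)
$$
is a measure of mass at most $F_\eta(k)$. Choose such $k_1$ and $k_2$ in the two sets. For each of them, integrate over the intervals $(t_{j-1},t_j)$ and pass to the limit along a subsequence that realizes the lower limit. Subtracting the two results proves the lemma. ∎

**Lemma A.4.** *There are curves $\rho'\in\mathcal A$, each bounded above and away from zero and with a smooth initial value, such that $\rho'\to\rho$ and $\limsup I(\rho')\le I(\rho)$.*

*Proof.* By (4.2), $\rho b=S(P(\rho))g$ with $g\in L^2_{t,x}$ and $g=0$ on $\{\rho=0\}$. Fix $\varepsilon$, take $k_1,k_2$ from Lemma A.3, and put $g^*=\mathbb 1_{k_1<\rho<k_2}\,g$. Then
$$
J^*=S(P(\rho^*))g^*-\nabla P(\rho^*)\in L^2_{t,x},\qquad\sup_t\|\rho_t^*-\rho_t\|_1\le C\varepsilon .
$$
Let $\rho_0'=\rho_0*\chi_\eta$, with $\eta$ so small that $\|\rho_0'-\rho_0\|_1\le\varepsilon$. Then $\mathcal F(\rho_0')\le\mathcal F(\rho_0)$.

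Choose $0<k_0\le\rho_0'\le k_3$ with $P(k_0)<P(k_1)$ and $P(k_3)>P(k_2)$. Redefine $P$ on $\mathbb R\setminus[k_0,k_3]$ to be continuous with slope one. Let $\tilde S\ge0$ be Lipschitz, equal to $S$ on $[P(k_1),P(k_2)]$, at most $S$ on $[P(k_0),P(k_3)]$, and zero elsewhere.

*Step 1: an implicit scheme.* Take grids $0=t_0<t_1<\cdots$ with steps $h_j\to0$, such that the step functions with values $J^*_{t_j}$ and $g^*_{t_j}$ converge in $L^2_{t,x}$ to $J^*$ and $g^*$. Such grids exist, by averaging over the shifts of a uniform grid. Put
$$
R_j=\frac1{h_j}\int_{t_{j-1}}^{t_j}J^*\,dt-J^*_{t_j},\qquad\text{so that}\qquad\sum_jh_j\|R_j\|_2^2\to0 .
$$
Define $\rho_j'\in L^2$, with $P(\rho_j')\in H^1$, by
$$
\rho'_j-\rho'_{j-1}=h_j\operatorname{div}\big(\nabla P(\rho_j')-\tilde S(P(\rho_j'))\,g^*_{t_j}-R_j\big).\tag{A.2}
$$
If the argument of $\tilde S$ is frozen, this is a strictly convex minimization problem for $P(\rho_j')$. Schauder's theorem then gives a solution of (A.2). The sequence $\rho^*_{t_j}$ solves the same scheme with the additional source $\nu_j$.

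*Step 2: comparison in $L^1$.* Put $d_j=\rho'_j-\rho^*_{t_j}$ and $z=P(\rho_j')-P(\rho^*_{t_j})$. Following a standard device for Stefan problems (compare [BP05]), test the difference of the two schemes with the truncation of $z/\theta+\zeta$ to $[-1,1]$. Here $\zeta$ is smooth, $|\zeta|\le1$ and $0<\theta<1$. The gradient terms are bounded below by
$$
-Ch_j\int_{\{0<|z|\le2\theta\}}\big(|\nabla z|+|g^*_{t_j}|\big)\big(|\nabla z|+|\nabla\zeta|\big),
$$
which vanishes as $\theta\to0$. The test function tends to $\operatorname{sgn}d_j$ where $z\ne0$, and equals $\zeta$ where $z=0$. Letting $\zeta\to\operatorname{sgn}d_j$, we obtain
$$
\|d_j\|_1\le\|d_{j-1}\|_1+|\nu_j|(\mathbb T).
$$
Hence $\|\rho_j'-\rho_{t_j}\|_1\le C\varepsilon$ for all $j$.

*Step 3: the limit.* Let $\rho'_h$ be the step function with values $\rho_j'$. Testing (A.2) with $P(\rho_j')$ bounds $\rho_h'$ in $L^\infty_tL^2_x$ and $P(\rho_h')$ in $L^2_tH^1_x$. It also bounds the difference quotients in $L^2_tH^{-1}_x$. So a subsequence converges to some $\rho'$ in $H^{-1}$, uniformly in time. It follows that
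$$
\iint(\rho_h'-\rho')\big(P(\rho_h')-P(\rho')\big)\to0 .
$$
As $P$ is monotone and Lipschitz, $P(\rho_h')\to P(\rho')$ in $L^2$. Therefore
$$
\dot\rho'=\Delta P(\rho')-\operatorname{div}\big(\tilde S(P(\rho'))g^*\big),\qquad\sup_t\|\rho_t'-\rho_t\|_1\le C\varepsilon .
$$
Testing (A.2) with $(P(\rho'_j)-P(k_3))_+$ gives $\sup_j\|(\rho_j'-k_3)_+\|_2^2\le C\sum_jh_j\|R_j\|_2^2$, and similarly at $k_0$. Thus $k_0\le\rho'\le k_3$, so the modification of $P$ plays no role. Finally,
$$
I_T(\rho')\le\frac14\iint|g|^2\,\frac{S(P(\rho'))^2}{\rho'} .
$$
By (4.2) and dominated convergence, the right-hand side tends to $I_T(\rho)$ as $\varepsilon\to0$. ∎

**Lemma A.5.** *Proposition A.2 holds for each curve $\rho'$ of Lemma A.4.*

*Proof.* Let $b'\in L^2_{t,x}$ be the optimal drift of $\rho'$. Choose a smooth $b$ with $\|\rho'(b-b')\|_{L^2_{t,x}}\le\varepsilon$. We steer towards $\rho'$ with a strong feedback:
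$$
\dot\rho^K=\Delta P(\rho^K)-\operatorname{div}\big(\rho^K(b-K\nabla\psi)\big),\qquad-\Delta\psi=\rho^K-\rho',\qquad\rho_0^K=\rho_0'.\tag{A.3}
$$

To construct a solution, first replace $P$ by smooth approximations with positive derivative, and $\rho'$ by mollifications. The equation is then uniformly parabolic, and it has a classical solution as long as that solution stays bounded. Its zeroth-order term is
$$
-\rho^K\big(\operatorname{div}b+K(\rho^K-\rho')\big).
$$
If $Kk_0>2\|\operatorname{div}b\|_\infty$, the maximum principle gives $k_0/2\le\rho^K\le2k_3$. The compactness argument of Step 3 above then yields a solution $\rho^K\in\mathcal A$ of (A.3) with the same bounds. Since $\Delta\psi$ is bounded and weakly continuous in time, the drift $b-K\nabla\psi$ is regular.

Computing as in (A.1), we find
$$
\frac d{dt}\frac12\|\nabla\psi\|_2^2\le\Big(C\|\nabla b\|_\infty-\frac{Kk_0}2\Big)\|\nabla\psi\|_2^2+\|\rho'(b-b')\|_2\|\nabla\psi\|_2 .
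$$
For large $K$ this gives
$$
\|K\nabla\psi\|_{L^2_{t,x}}\le4\varepsilon/k_0,\qquad\sup_t\|\nabla\psi\|_2^2=O(1/K).
$$
So $\rho^K\to\rho'$ as $K\to\infty$. Since $b$ is smooth, $\iint\rho^K|b|^2\to\iint\rho'|b|^2$. Therefore
$$
\limsup_{K\to\infty}\Big(\iint\rho^K|b-K\nabla\psi|^2\Big)^{1/2}\le\Big(\iint\rho'|b'|^2\Big)^{1/2}+C(k_0,k_3)\,\varepsilon .
$$
Let $\varepsilon\to0$. ∎

Proposition A.2 now follows from Lemmas A.4 and A.5 by a diagonal argument.

## References

[ADPZ11] S. Adams, N. Dirr, M. A. Peletier, J. Zimmer. From a large-deviations principle to the Wasserstein gradient flow: a new micro-macro passage. *Comm. Math. Phys.* 307 (2011).

[BL99] P. Buttà, J. L. Lebowitz. Hydrodynamic limit of Brownian particles interacting with short- and long-range forces. *J. Stat. Phys.* 94 (1999).

[Bob99] S. G. Bobkov. Isoperimetric and analytic inequalities for log-concave probability measures. *Ann. Probab.* 27 (1999).

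[BP05] D. Blanchard, A. Porretta. Stefan problems with nonlinear diffusion and convection. *J. Differential Equations* 210 (2005).

[CC95] L. A. Caffarelli, X. Cabré. *Fully Nonlinear Elliptic Equations.* AMS, 1995.

[DG87] D. A. Dawson, J. Gärtner. Large deviations from the McKean–Vlasov limit for weakly interacting diffusions. *Stochastics* 20 (1987).

[DPZ13] M. H. Duong, M. A. Peletier, J. Zimmer. GENERIC formalism of a Vlasov–Fokker–Planck equation and connection to large-deviation principles. *Nonlinearity* 26 (2013).

[FG23] B. Fehrman, B. Gess. Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift. *Invent. Math.* 234 (2023).

[FLR20] F. Flandoli, M. Leocata, C. Ricci. On the macroscopic limit of Brownian particles with local interaction. arXiv:2006.01781.

[FS84] E. B. Fabes, D. W. Stroock. The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations. *Duke Math. J.* 51 (1984).

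[GH26] B. Gess, D. Heydecker. The porous medium equation: multiscale integrability in large deviations. arXiv:2602.09547.

[GNP19] N. Gavish, P. Nyquist, M. A. Peletier. Large deviations and gradient flows for the Brownian one-dimensional hard-rod system. arXiv:1909.02054.

[GPV88] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118 (1988).

[GRS24] A. Guerra, B. Raiţă, M. Schrecker. Compensation phenomena for concentration effects via nonlinear elliptic estimates. *Ars Inveniendi Analytica* (2024), Paper No. 1.

[JKO98] R. Jordan, D. Kinderlehrer, F. Otto. The variational formulation of the Fokker–Planck equation. *SIAM J. Math. Anal.* 29 (1998).

[KL99] C. Kipnis, C. Landim. *Scaling Limits of Interacting Particle Systems.* Springer, 1999.

[KOV89] C. Kipnis, S. Olla, S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. *Comm. Pure Appl. Math.* 42 (1989).

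[Léo12] C. Léonard. Girsanov theory under a finite entropy condition. *Séminaire de Probabilités XLIV*, Springer, 2012.

[MPR14] A. Mielke, M. A. Peletier, D. R. M. Renger. On the relation between gradient flows and the large-deviation principle, with applications to Markov chains and diffusion. *Potential Anal.* 41 (2014).

[OV91] S. Olla, S. R. S. Varadhan. Scaling limit for interacting Ornstein–Uhlenbeck processes. *Comm. Math. Phys.* 135 (1991).

[Rue69] D. Ruelle. *Statistical Mechanics: Rigorous Results.* Benjamin, 1969.

[S+26] S. Saha, S. Jangid, T. Arnoulx de Pirey, J. U. Klamser, T. Sadhu. A bottom-up approach to fluctuating hydrodynamics: coarse-graining of stochastic lattice gases and the Dean–Kawasaki equation. arXiv:2601.02319.

[Ser18] D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. *Ann. Inst. H. Poincaré C* 35 (2018).

[Tal96] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).

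[Tre02] C. Tremoulet. Hydrodynamic limit for interacting Ornstein–Uhlenbeck particles. *Stochastic Process. Appl.* 102 (2002).

[Uch00] K. Uchiyama. Pressure in classical statistical mechanics and interacting Brownian particles in multi-dimensions. *Ann. Henri Poincaré* 1 (2000).

[Var91] S. R. S. Varadhan. Scaling limits for interacting diffusions. *Comm. Math. Phys.* 135 (1991).
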